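\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\e}{\mathsf{e}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\mathfrak{d}}

\begin{document}

\title[Lozenge tilings with random weights]
{Ground states of lozenge tilings with random weights are polylogarithmically flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

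\begin{abstract}
We study lozenge tilings in which the horizontal lozenges carry independent exponential costs. For planar boundary conditions of any non-frozen slope we prove that, in a region of diameter $n$, the height function of the cheapest tiling stays within $(\log n)^C$ of the plane. The roughness exponent is therefore zero, as predicted in the physics literature for dimers with independent random weights.

The proof approximates the weights by periodic ones of large period. We find the exact law of their tropical spectral data, prove a local law for the spectral curve, and deduce that the difference of two ground states is nearly holomorphic. An induction on scales then gives the bound.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A plane partition, drawn as a pile of cubes and viewed along the main diagonal, becomes a tiling by lozenges of three types. The surface of the pile is described by the \textit{height function} of the tiling. This paper is about the size of the fluctuations of that surface when the weights are inhomogeneous.

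Mkrtchyan \cite{Mk} let the weight of a cube alternate from one diagonal slice to the next, and showed that this changes both the frozen boundary and the local statistics. For weights with a fixed period in both directions the ergodic Gibbs measures were described in \cite{KOS}; their height variance grows at most logarithmically. Weights that are random but constant along one direction were considered in \cite{BPZ}, where fluctuations of order $\sqrt n$ appear.

Much less is known when every site has its own independent weight. Such models are believed to belong to the Cardy--Ostlund class \cite{CO}, \cite{TD}, in which the height variance at distance $n$ is of order $\log^2n$. Simulations support this at zero temperature \cite{ZMS} and at positive temperature \cite{ZLH}. In particular the disorder should not produce power-law roughness, as it does for a single directed polymer. The closest rigorous work is that of Duits and Van Peski \cite{DVP} on the Aztec diamond with Gamma weights. They determined the free energy and found fluctuations of order $n^{2/3}$ at turning points. We know of no earlier bound of the form $n^{o(1)}$ on the height fluctuations of a non-frozen planar dimer model with independent, identically distributed weights.

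\subsubsection*{The spectral transform}
Kenyon and Okounkov \cite{KO} showed that periodic weights are encoded by a Harnack curve with a divisor, and that the areas of the holes of its amoeba serve as coordinates. Goncharov and Kenyon \cite{GK} built an integrable system on this correspondence, and Fock \cite{Fo} inverted it with theta functions. At zero temperature the curve becomes tropical \cite{BB}, and Fock's formula is written with the tropical theta function of \cite{MZ}; see \cite{IT} for the Toda lattice and \cite{Ge} for dimers. Our formula \eqref{eq:fock} is of this kind. We need it as a measure preserving bijection which also describes the ground states, and we prove these properties directly.

\subsection{Main results}
Give each possible position of a horizontal lozenge an independent exponential cost of mean $1$, and give the other lozenges cost $0$. A tileable region almost surely has a unique tiling of minimal cost, its \textit{ground state}. A \textit{slope} is a triple $s=(s_1,s_2,s_3)$ of lozenge densities, and $f\mapsto s\wedge f$ is the corresponding linear height function (see Section \ref{sec:notation}).

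\begin{theorem}
\label{thm:main}
Let $s_1,s_2,s_3>0$ have sum $1$. There is a constant $C=C(s)$ such that for every $K$ and all large $n$ the following holds with probability at least $1-n^{-K}$. For every tileable simply connected region $\Omega$ in the disc of radius $n$ about the origin, the height function $h$ of the ground state satisfies
\begin{equation*}
\max_{f\in\Omega}|h(f)-s\wedge f|\leq\max_{f\in\partial\Omega}|h(f)-s\wedge f|+(\log n)^C.
\end{equation*}
\end{theorem}

The non-horizontal lozenges form disjoint directed paths, and the horizontal ones occupy the sites that the paths miss. The ground state is thus an optimal family of disjoint paths in exponential last passage percolation. A single optimal path wanders by $n^{2/3}$, and the total width of $k$ disjoint paths was studied in \cite{BGHH}. Theorem \ref{thm:main} says that at positive density, with evenly spaced endpoints, each path stays within a power of $\log n$ of a straight line.

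The theorem identifies the roughness exponent but not the predicted power of the logarithm. We prove no lower bound, and we do not treat positive temperature or other distributions. The proof has three parts.

\subsubsection{The spectral curve}
In Section \ref{sec:transform} we repeat the random costs periodically. We show that the spectral curve has an explicit law in terms of the areas of its holes, and that the remaining variables are independent uniform phases (Theorem \ref{thm:law}). In Section \ref{sec:shape} we deduce that the minimal cost, as a function of the slope, is nearly quadratic down to almost microscopic scales (Theorem \ref{thm:local}). That section uses the concave functional of Donaldson \cite{Do} and the perturbation method of Caffarelli \cite{Ca}.

\subsubsection{Dependence on the slope}
The height at a fixed point, regarded as a function of the slope, is itself the ground state of a discrete Gaussian model on the spectral curve, shifted by the uniform phases. In Section \ref{sec:slope} we use this to show that a small change of slope changes the height function and its dual potential by nearly linear functions (Theorem \ref{thm:response}).

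\subsubsection{Height fluctuations}
The difference of two ground states, together with the difference of their potentials, is an orientation preserving map of the plane. Comparison with the nearly linear maps above shows that it is nearly holomorphic (Section \ref{sec:monotone}). So the $\bar\partial$ derivative of a ground state is almost a local function of the costs, and in Section \ref{sec:height} we bound it using independence. This part adapts ideas from homogenization: Minty's monotonicity argument, the compactness method of \cite{AL}, and the additive structure of \cite{AKM} and \cite{DGO}.

\section{Background and notation}

\subsection{Notation}
\label{sec:notation}
Let $\e_1,\e_2,\e_3$ be the standard basis of $\R^3$, let $\mathbf 1$ be their sum, and put $x\wedge y=\frac13\det(\mathbf 1,x,y)$. We project along $\mathbf 1$ to the plane $\mathbf 1^\perp$, where $x\wedge y=x_1y_2-x_2y_1$. The points of $\Z^3$ with coordinate sums $-1$, $1$ and $0$ are the black vertices, white vertices and faces of the honeycomb lattice. The edge of type $i$ at a black vertex $b$ joins it to $w_i=b+\mathbf 1-\e_i$. Tilings are perfect matchings. The edge of type $3$ at $b$ has cost $\omega(b)$, and the other edges have cost $0$. The height function of a matching $m$ satisfies $h(f)\in\e_3\wedge f+\Z$ and
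\begin{equation}
\label{eq:height}
h(b+\e_j)-h(b+\e_k)=1_{bw_i\in m}-\tfrac13\qquad\text{for cyclic }(i,j,k).
\end{equation}
Slopes form the triangle $\cN$ with corners $\e_1,\e_2,\e_3$. We use $(\rho_1,\rho_2)$ as Euclidean coordinates on it.

A \textit{potential} for $m$ is a function $\Phi$ on vertices such that the slack $\operatorname{cost}(bw)-\Phi(b)+\Phi(w)$ is non-negative on all edges and zero on $m$. Edges of zero slack are \textit{tight}. The maximum of potentials for $m$ is a potential for $m$. We call $\Phi$ \textit{maximal} if $\Phi+\eta1_W$ is never a potential for $m$ when $\eta>0$ and $W$ is finite and non-empty.

The slope $s$ is fixed throughout. The positive constants $c,C$ depend only on $s$ and change from line to line. We write $\D(x,r)$ for a disc, and $\D_r=\D(0,r)$.

\subsection{Periodic weights}
Let $N$ be a large prime. Until Section \ref{sec:height} we put $n=\sqrt N$ and take the costs periodic under a lattice $\Lambda=\{f:f_2\equiv\alpha f_1 \bmod N\}$, with $1\leq\alpha\leq N-2$, such that
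\begin{equation}
\label{eq:lattice}
|y|\geq cn\quad\text{and}\quad|y_iy_j|\geq N/\log^2N\qquad\text{for all }y\in\Lambda\setminus N\Z^3,\ i\neq j.
\end{equation}
Such an $\alpha$ exists. Indeed, a vector $y\notin N\Z^3$ lies in at most one of these lattices, and then has no zero coordinate. For small $c$ fewer than $N/2$ such vectors violate \eqref{eq:lattice}.

The slopes of periodic matchings form the set $P=\cN\cap(\e_3+\Lambda/N)$, which consists of the three corners and $g=(N-1)/2$ interior points. Each $\e_j-\e_k$ generates the faces modulo $\Lambda$. By \eqref{eq:height}, a periodic matching, even a fractional one, is therefore determined by its slope and its edges of any one type. Let $N\sigma(p)$ be the minimal cost per period of a matching of slope $p\in P$. We extend $\sigma$ to $\cN$ as the lower convex envelope of these values.

We use a parameter $L$ with $\log^3N\leq L\leq N^{c_0}$, where $c_0>0$ is small compared with all other exponents. An event is \textit{likely} if its probability is at least $1-N^Ce^{-L}$.

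\subsection{The Monge--Amp\`ere equation}
For a convex function $u$ on a convex domain $\Omega\subset\D_1$, let $\mu_u(E)$ be the area of the set of its subgradients over $E$. We use the following facts; see \cite{Fi}, and \cite{Ha} for domains that are not strictly convex.
\begin{itemize}
\item We have $\mu_{u+u'}\geq\mu_u+\mu_{u'}$. If $u\leq u'$ in an open set $E\Subset\Omega$, with equality on $\partial E$, then $\mu_u(E)\geq\mu_{u'}(E)$. The absolutely continuous part of $\mu_u$ has density $\det D^2u$.
\item There is a unique convex function with a prescribed finite measure and the boundary values of a given continuous convex function. If $u=u'$ on $\partial\Omega$, the comparison principle and Alexandrov's estimate give
\begin{equation}
\label{eq:alex}
|u(x)-u'(x)|^2\leq C\|\mu_u-\mu_{u'}\|\dist(x,\partial\Omega).
\end{equation}
\item (Heinz \cite{He}.) If $\mu_u$ has constant density $\dd>0$ on $\D_1$ and $|u|\leq M$, then $\|u\|_{C^3(\D_{1/2})}\leq C(M,\dd)$.
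\end{itemize}

\begin{lemma}
\label{lem:stable}
Let $u=u'$ on $\partial\Omega$, and let $M\geq1$ bound $|u|$ and the masses of $\mu_u,\mu_{u'}$. Suppose $\Omega$ is divided into cells $Z$ of diameter at most $\delta$ with $\sum_Z|\mu_u(Z)-\mu_{u'}(Z)|\leq\delta$. Then $|u-u'|\leq CM\delta^{1/11}$.
\end{lemma}

\begin{proof}
By \eqref{eq:alex}, $|u'|\leq CM$, so the roles of $u,u'$ are symmetric. Suppose $\max(u'-u)=4\eta$, with $\eta$ at least a large multiple of $M\delta^{1/11}$. For $2\eta\leq a\leq3\eta$ let $E_a=\{u'+\eta|x|^2-u>a\}$. By \eqref{eq:alex} this set is at distance at least $c\eta^2/M$ from $\partial\Omega$. Near it our functions are $K$-Lipschitz with $K=CM^2/\eta^2$, so it contains a disc of radius $c\eta/K$. Hence
\begin{equation*}
\mu_{u'}(E_{a-K\delta})\geq\mu_u(E_a)-\delta\geq\mu_{u'}(E_a)+4\eta^2|E_a|-\delta\geq\mu_{u'}(E_a)+c\eta^4/K^2.
\end{equation*}
Repeating this $\lfloor\eta/K\delta\rfloor$ times gives $M\geq c\eta^{11}/(M^6\delta)$, a contradiction.
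\end{proof}

\section{The spectral transform}
\label{sec:transform}

In this section $\omega\in\R^N$ may have entries of either sign. It is \textit{generic} if they are linearly independent over $\mathbb Q$.

\subsection{From weights to spectral data}
Let $\omega$ be generic. For each $p\in P$ there is a unique cheapest matching $m^p$. Let $h^p$ be its height function, normalized at the corners by $h^{\e_i}(f)=\e_i\wedge f$.

\subsubsection{The triangulation}
A fractional matching of slope $p$ has a real height function $h$. Rounding down $h(f)-\e_3\wedge f+\upsilon$, with $\upsilon$ uniform in $[0,1]$, writes it as an average of matchings of slope $p$. So $m^p$ is also the unique fractional minimizer, and each $p\in P$ is a vertex of the graph of $\sigma$.

A domain of linearity of $\sigma$ thus contains no points of $P$ besides its vertices, so it is a triangle or a parallelogram. For a parallelogram with $p+p'=q+q'$, genericity gives $m^p+m^{p'}=m^q+m^{q'}$. The two pairs then superimpose to the same system of disjoint cycles on the torus, which forces $p-p'$ and $q-q'$ to be parallel. This is impossible, so $\sigma$ defines a triangulation of $\cN$ with vertex set $P$.

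On a triangle $v$ write $\sigma(\rho)=B_v\cdot\rho$ with $B_v\in\R^3$. Let $v_i$ be the triangle containing the side $\rho_i=0$. For an interior edge $e=(p,q)$ with triangles $e^+$ on its left and $e^-$ on its right, put
\begin{equation*}
du(e)=u(q)-u(p),\qquad d^*\varphi(e)=\varphi(e^+)-\varphi(e^-).
\end{equation*}
Define conductances $\gamma_e>0$ by
\begin{equation}
\label{eq:gamma}
d^*B(e)\cdot y=\gamma_e\,(q-p)\wedge y\qquad\text{for }y\in\mathbf 1^\perp.
\end{equation}
The set of subgradients of $\sigma$ at $p$ is a polygon, the \textit{hole} of $p$. The holes of $p$ and $q$ share a segment $e^*$ of length $\gamma_e|e|$. These segments are the bounded edges of the tropical spectral curve.

A \textit{flow} is an antisymmetric function $J$ on interior edges, thought of as a flow on the dual graph. Define $\partial J$ by $\sum_eJ(e)d^*\varphi(e)=\sum_v\varphi(v)\partial J(v)$, and put $\langle J,J'\rangle=\sum_e\gamma_eJ(e)J'(e)$. The flows with $\partial J=0$ are the $du$ with $u$ vanishing at the corners. Let $\cL$ be the Laplacian with conductances $\gamma_e$ and zero boundary values at the corners.

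\subsubsection{Potentials}
For adjacent $p,q$ the symmetric difference of $m^p$ and $m^q$ is a union of disjoint cycles on the torus. By uniqueness no subfamily has zero total homology. Since $q-p$ is primitive there is only one cycle, which we call the \textit{wall} of $(p,q)$.

Say that $\Phi$ has \textit{period} $B$ if $\Phi(x+y)=\Phi(x)+B\cdot y$ for $y\in\Lambda$. For such $\Phi$ and any periodic fractional matching of slope $\rho$,
\begin{equation}
\label{eq:slack}
\text{mean cost}=B\cdot\rho+\text{const}+\text{mean slack}.
\end{equation}
Let $p$ be a vertex of $v$. By linear programming duality $m^p$ has a potential of period $B_v$. By \eqref{eq:slack}, every such potential also serves the other two vertices of $v$, and its slacks are bounded (take the uniform fractional matching). The three walls of $v$ are tight and intersect each other, so the potential is determined on them up to a constant. Let $\Phi_v$ be the largest potential of period $B_v$ with given values on the walls.

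This potential is maximal for $m^p$. Suppose it could be raised on a finite set $W$. Then $W$ misses the lifts of the walls at $p$, since these are infinite tight alternating paths. Raising $\Phi_v$ on $W+\Lambda$ would then contradict its definition.

Fix an interior edge $e=(p,q)$. The lifts of its wall cut the plane into strips on which $h^q-h^p$ equals an integer $k$. By \eqref{eq:gamma} there is a constant $\vartheta_e$ such that $\Phi_{e^+}-\Phi_{e^-}=\gamma_e(k\pm\frac12)-\vartheta_e$ on the two walls of the $k$-th strip. In each strip replace $\Phi_{e^+}$ by its maximum with $\Phi_{e^-}+\gamma_e(k-\frac12)-\vartheta_e$. The result is a potential of the same period with the same values on the wall, so it equals $\Phi_{e^+}$. Together with the symmetric argument this shows that, inside the strip, $\Phi_{e^+}-\Phi_{e^-}$ lies between its two boundary values.

Decompose $\vartheta=\gamma\,dt+d^*\varphi$, with $t$ vanishing at the corners, and add the constant $\varphi(v)$ to $\Phi_v$. Write $H^f(p)=h^p(f)$ and $\Phi^x(v)=\Phi_v(x)$. We have shown that for every face $f$ and every vertex $x$ on its boundary
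\begin{equation}
\label{eq:cert}
\big|\gamma_e\,d(H^f-t)(e)-d^*\Phi^x(e)\big|\leq\gamma_e/2.
\end{equation}
Since $k^2\geq|k|$ for integers, it follows that for every integer flow $K$
\begin{equation}
\label{eq:cert2}
\tfrac12\|d(H^f-t)+K\|^2\geq\tfrac12\|d(H^f-t)\|^2+\sum_v\Phi^x(v)\,\partial K(v).
\end{equation}

\subsubsection{Recovering the weights}
For an integer combination $D$ of triangles with sum zero let
\begin{equation*}
\tau(D)=\min\{\tfrac12\|J-dt\|^2:J\text{ an integer flow},\ \partial J=D\}.
\end{equation*}
It depends only on $\sigma$ and on $t\in(\R/\Z)^g$. Put $[x]=\sum_ix_iv_i$ and $\tau(f)=\tau(-[f])$. We have $\partial\,dH^f=-[f]$, so by \eqref{eq:cert2} the flow $dH^f$ attains $\tau(f)$.

Let $f,f'$ be adjacent faces and $x$ a vertex of both. Then $d(H^f-H^{f'})$ takes the values $0,\pm1$. Where it is non-zero, \eqref{eq:cert} forces $d^*\Phi^x=\gamma\,d(\frac12H^f+\frac12H^{f'}-t)$. Hence
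\begin{equation*}
\tau(f)-\tau(f')=\sum_i(f'_i-f_i)\Phi_{v_i}(x).
\end{equation*}
Let $\nabla_i$ be the forward difference along $\e_i-\e_3$. Using the last formula with $x=w_3$ and with $x=b$ gives
\begin{equation*}
\nabla_1\nabla_2\tau(b+\e_3)=\big(\Phi_{v_1}(b)-\Phi_{v_1}(w_3)\big)-\big(\Phi_{v_3}(b)-\Phi_{v_3}(w_3)\big).
\end{equation*}
Edges of type $3$ are tight for $\Phi_{v_1}$, so the first bracket is $\omega(b)$. Edges of types $1$ and $2$ are tight for $\Phi_{v_3}$, and they form a single cycle on the torus. So, up to a constant,
\begin{equation}
\label{eq:v3}
\Phi_{v_3}(w)=B_{v_3}\cdot w,\qquad\Phi_{v_3}(b)=B_{v_3}\cdot(b+\e_3).
\end{equation}
We conclude that
\begin{equation}
\label{eq:fock}
\omega(b)=\nabla_1\nabla_2\tau(b+\e_3)+B_{v_3}\cdot\e_3.
\end{equation}

\subsection{From spectral data to weights}
Now take any convex $\sigma$ which defines a triangulation with vertex set $P$ and vanishes at $\e_1,\e_2$. Take any $t$ for which each $\tau(f)$ has a unique minimizer; this excludes a null set. Write the minimizer as $dH^f$ with $H^f(\e_i)=\e_i\wedge f$, and define $\omega$ by \eqref{eq:fock}. We show that $f\mapsto H^f(p)$ is the height function of a cheapest matching of slope $p$, of cost $N\sigma(p)$.

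For $y\in\Lambda$ let $l_y(p)=p\wedge y$. The flow $dl_y$ is integral and $\partial\,dl_y=-[y]$. By \eqref{eq:gamma},
\begin{equation}
\label{eq:quasi}
\tau(D-[y])=\tau(D)+\sum_vD(v)B_v\cdot y+\tfrac12\|dl_y\|^2,\qquad H^{f+y}=H^f+l_y.
\end{equation}
In particular $\omega$ is periodic.

We recall the shortest path rule for convex cost flows \cite[Chapter 14]{AMO}. Fix a minimizer for $D$, and let the length of an oriented dual edge be the cost of adding one unit of flow along it. There are no negative cycles, $\tau(D+v-v')=\tau(D)+\dist(v',v)$, and adding a shortest path gives a minimizer.

Thus $d(H^{b+\e_2}-H^{b+\e_3})$ is a simple path from $v_2$ to $v_3$. The function $H^{b+\e_2}-H^{b+\e_3}+\frac13$ is the indicator of the set $R_1\ni\e_1$ which this path cuts off. The same holds cyclically. By \eqref{eq:height} and \eqref{eq:quasi}, $h^p(f)=H^f(p)$ is the height function of a periodic matching $m^p$ of slope $p$, and $bw_i\in m^p$ exactly when $p\in R_i$.

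For a triangle $v$ put $X_i=\tau(v-[w_i])+\tau(b+\e_i)$. With distances based at $D=-[b+\e_3]$,
\begin{align*}
X_1-2\tau(D)&=\dist(v_2,v)+\dist(v_1,v_3),\\
X_2-2\tau(D)&=\dist(v_1,v)+\dist(v_2,v_3).
\end{align*}
If $v$ has a vertex in $R_1$, every path from $v_1$ to $v$ meets the shortest path from $v_2$ to $v_3$. Exchanging their tails gives $X_1\leq X_2$. By symmetry, $X_i$ is the least of the three numbers whenever $v$ has a vertex in $R_i$. Define
\begin{equation*}
\Phi(w)=\tau(v-[w])-\tau(v_3-[w])+B_{v_3}\cdot w,\qquad\Phi(b)=\min_i\big(\operatorname{cost}(bw_i)+\Phi(w_i)\big).
\end{equation*}
By \eqref{eq:fock}, $\operatorname{cost}(bw_i)+\Phi(w_i)-X_i$ does not depend on $i$. So $\Phi$ is a potential for $m^p$ at each vertex $p$ of $v$, and by \eqref{eq:quasi} it has period $B_v$. By \eqref{eq:slack} each $m^p$ is cheapest, and its mean cost differs from $\sigma(p)$ by a constant. The constant vanishes, as one sees at $p=\e_1$.

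\subsection{The law of the spectral data}
Near almost every $(\sigma,t)$ the triangulation and the $h^p$ are constant. There $\omega$ is linear in $\sigma$ and $u=\cL t$, with $\partial\omega/\partial u_p=-\nabla_1\nabla_2h^p$. Identify $m^p$ with the indicator of its edges of type $3$, and let $\tilde m^p$ be its part of mean zero. By \eqref{eq:height},
\begin{equation*}
\partial\omega/\partial u_p=T\tilde m^p,\qquad T=-\nabla_1\nabla_2(\nabla_1-\nabla_2)^{-1}.
\end{equation*}
The operator $T$ acts on the $2g$-dimensional space of periodic functions of mean zero. The Fourier transform shows that it is antisymmetric and that $|\det T|=N$.

We have $m^p\cdot\omega=N\sigma(p)$ identically. Differentiating in $\sigma$ shows that $m^{\e_3}\equiv1$ and the $m^p$ with $p$ interior are independent, so the $\tilde m^p$ span a space $V$ of dimension $g$. Differentiating in $u$ gives $TV=V^\perp$. By antisymmetry $T:V\to V^\perp$ multiplies volume by $\sqrt N$, which is also the length of $m^{\e_3}$. It follows that $d\omega=d(N\sigma)\,du$.

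In particular almost all $(\sigma,t)$ give a generic $\omega$. A generic $\omega$ determines $\sigma$ and the $m^p$, and then $t$ modulo $1$, because the $T\tilde m^p$ are independent. Every generic $\omega$ occurs, by the first part of this section. So \eqref{eq:fock} is a bijection up to null sets.

Let $a_p$ be $N$ times the area of the hole of an interior point $p$, and let $S=\sum_b\omega(b)=N\sigma(\e_3)$. Then
\begin{equation*}
\sigma=\sigma^a+(S/N)\rho_3,
\end{equation*}
where $\sigma^a$ vanishes on $\partial\cN$ and has Monge--Amp\`ere measure $N^{-1}\sum_pa_p\delta_p$. Every $a\in\R_+^g$ occurs exactly once. Moving the sides of the holes gives $\partial a/\partial(N\sigma)=-\cL$, which is continuous in $\sigma$. Hence $d\omega=dS\,da\,dt$.

Let $p_*$ be the point of $P$ with third coordinate $1/N$. Matchings of that slope have one edge of type $3$ per period, in any position, so $\min\omega=N\sigma(p_*)$. Put $\cH(a)=-N^2\sigma^a(p_*)$. Then $\omega\geq0$ is equivalent to $S\geq\cH(a)$, and we have proved the following.

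\begin{theorem}
\label{thm:law}
For independent exponential costs, $(S,a,t)$ has density $e^{-S}1_{S\geq\cH(a)}$ on $\R\times\R_+^g\times(\R/\Z)^g$. In particular $t$ is uniform and independent of $\sigma$.
\end{theorem}

\begin{remark}
\label{rem:beta}
The gradient $\beta=\nabla\cH=N\cL^{-1}\delta_{p_*}$ is non-negative, and harmonic at interior points other than $p_*$. Since $\cH$ is homogeneous of degree $\frac12$, we have $\sum_pa_p\beta_p=\cH/2$.
\end{remark}

\section{The shape of the spectral curve}
\label{sec:shape}

From now on the costs are exponential. It is likely that $\max\omega\leq L$ and $|S-N|\leq Ln$. We always have $0\leq\sigma\leq(S/N)\rho_3$. We will use the fact that $\Delta\sigma$ has linear density $\gamma_e|e|$ on the edge $e$, while the Laplacian of the Legendre transform of $\sigma$ has linear density $|e|$ on $e^*$.

\subsection{Estimates up to the boundary}
There are at most $N^{Np_i}$ periodic matchings of slope $p$. Each has cost below $Np_3-u$ with probability at most $e^{-u^2/2N}$. Taking $u=LN\sqrt{p_i}$, we find it likely that
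\begin{equation}
\label{eq:holder}
|\sigma^a(\rho)|\leq CL\min_i\sqrt{\rho_i}
\end{equation}
on $P$, and hence on $\cN$. If $B\cdot\rho$ supports $\sigma^a$ at $p$, evaluation at the corners gives
\begin{equation}
\label{eq:Bbound}
-|\sigma^a(p)|/p_i\leq B_i\leq0.
\end{equation}

For interior $p$ let $\gamma_p=\sum_{e\ni p}\gamma_e$. Suppose that $p_1\leq p_2\leq p_3$; the other orders are treated in the same way. Going around the hole and using \eqref{eq:gamma} and \eqref{eq:Bbound},
\begin{equation*}
\sum_{e=(p,q)}\gamma_e|q_2-p_2|\leq\frac{4|\sigma^a(p)|}{p_1},\qquad\sum_{e=(p,q)}\gamma_e|q_1-p_1|\leq\frac{4|\sigma^a(p)|}{p_2}.
\end{equation*}
By Cauchy--Schwarz, \eqref{eq:lattice} and \eqref{eq:holder}, we get $\gamma_p^2\leq L^3N/p_2$.

Let $\delta=N^{-1/5}$. By \eqref{eq:lattice} the points with $p_1\leq\delta$ have second coordinates at least $1/(\delta N\log^2N)$ apart. They contribute at most $L^C\delta N^2$ to $\sum\gamma_p^2$. Over the points with $\min p_i>\delta$ we have $\sum\gamma_p\leq CN/\delta$, because edges have length at least $c/n$ and $\Delta\sigma$ has mass at most $C/\delta$ on $\{\min\rho_i\geq\delta/2\}$. These points contribute at most $L^C(N/\delta)^{3/2}$. So it is likely that
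\begin{equation}
\label{eq:sumgamma}
\sum_p\gamma_p^2\leq L^CN^{9/5}.
\end{equation}

\subsection{The macroscopic limit}
We show that $\sigma$ is close to
\begin{equation*}
\bar\sigma(\rho)=\Big(\sqrt{(1-\rho_1)(1-\rho_2)}-\sqrt{\rho_1\rho_2}\Big)^2.
\end{equation*}

\subsubsection{Properties of $\bar\sigma$}
Write $\rho_i=\sin^2(\theta_i/2)$ for $i=1,2$, and $\phi=\theta_1+\theta_2$. Then $\bar\sigma=\cos^2(\phi/2)$ and $\partial_i\bar\sigma=-\sin\phi/\sin\theta_i$. The quadratic form $D^2\bar\sigma$ equals
\begin{equation*}
\frac12\Big(\frac{\sin\theta_2}{\sin\theta_1}\,d\theta_1^2-2\cos\phi\,d\theta_1d\theta_2+\frac{\sin\theta_1}{\sin\theta_2}\,d\theta_2^2\Big).
\end{equation*}
Let $\zeta=x+iy$ be the apex of the triangle with base $[0,1]$ and base angles $\theta_1,\theta_2$. By the law of sines the form above is proportional to $|d\zeta|^2$. Moreover,
\begin{equation*}
y=\frac{\sin\theta_1\sin\theta_2}{\sin\phi},\qquad\bar\dd:=\det D^2\bar\sigma=\frac4{y^2},\qquad\rho_3=\frac12\int_0^1\frac{y^2\,du}{|\zeta-u|^3}.
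\end{equation*}
The self-adjoint operator $\cA u=\operatorname{cof}(D^2\bar\sigma):D^2u$ therefore satisfies $\cA u\,d\rho=\operatorname{div}(\frac2y\nabla u)\,dx\,dy$. It annihilates $\rho_3$ and $\bar\beta=1/\bar\dd$.

Under the uniform law on $\cN$, the means of $\log\rho_1$ and $\log(1-\rho_1)$ are $-\frac32$ and $-\frac12$. The angle $\phi$ has density $\frac14(\sin\phi-\phi\cos\phi)$, so $\log\sin\phi$ has mean $\log2-\frac32$. As $\sin^2\theta_i=4\rho_i(1-\rho_i)$, this gives
\begin{equation}
\label{eq:logdet}
\int_{\cN}\log\bar\dd=|\cN|=\tfrac12.
\end{equation}

Let $\cN_\delta=\{\min\rho_i\geq\delta\}$. Choose $\delta_1,\delta_2,\delta_3,\delta_4$, each a sufficiently high power of the previous one, with $\delta_4=N^{-1/10}$. Divide $\cN_{\delta_3}$ into congruent triangular cells of size about $\delta_4$. Let $\dd$ be the density obtained by averaging $\mu_\sigma$ over each cell. Let $\sigma'$ have Monge--Amp\`ere density $\dd$ and agree with $\sigma$ on $\partial\cN_{\delta_3}$. Lemma \ref{lem:stable}, with $M=C\delta_3^{-2}$, gives $|\sigma'-\sigma|\leq\delta_3$.

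\subsubsection{A lower bound on the entropy}
Let a cell $Z$ contain $k_Z$ points of $P$, and let $\bar a_Z$ be the mean of $a$ over them. Lebesgue measure gives $\bar a_Z$ the density $k_Z^{k_Z}\bar a_Z^{k_Z-1}/(k_Z-1)!$. When $|S-N|\leq Ln$, all $a_p$ are at most $N^C$. By Theorem \ref{thm:law},
\begin{equation*}
\E\Big(1_{|S-N|\leq Ln}\prod_Z\bar a_Z^{\,1-k_Z}\Big)\leq\exp(-N+g+CN\delta_3\log N).
\end{equation*}
By Markov's inequality it is likely that $\sum_Z(k_Z-1)\log\bar a_Z\geq N/2-LN\delta_3$. Since $\log\dd\leq C\log N$, \eqref{eq:logdet} gives
\begin{equation}
\label{eq:entropy}
\int_{\cN_{\delta_2}}\log(\dd/\bar\dd)\geq-CL\delta_2.
\end{equation}

\subsubsection{An upper bound on the energy}
Let $\chi=(\min(\bar\beta,M\rho_3)-1/M)_+$ with $M=\delta_2^{-C}$. Then $\chi\geq(1-\delta_2)\bar\beta$ on $\cN_{\delta_2}$, and $\chi$ is supported in $\cN_{2\delta_3}$. We have $-\cA\chi=\nu_+-\nu_-$, where $\nu_\pm$ are positive measures of equal mass and $\nu_+$ lives on the curve $\bar\beta=M\rho_3$.

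The integral $\int\rho_3\,d\nu_+$ is at most the flux of the divergence free field $\frac2y(\rho_3\nabla\bar\beta-\bar\beta\nabla\rho_3)$ through that curve. This flux enters through the real axis with density $1_{[0,1]}$, so it equals $1$. As $\rho_3\geq M^{-2}$ on the support of $\chi$, the masses of $\nu_\pm$ are at most $M^2$. Therefore
\begin{equation*}
\int\chi\,\cA\sigma'=\int\big((S/N)\rho_3-\sigma'\big)\,d(\nu_+-\nu_-)\leq S/N+2M^2\delta_3,
\end{equation*}
and so $\int_{\cN_{\delta_2}}\bar\beta\cA\sigma'\leq1+C\delta_2$.

\subsubsection{Comparison of the two bounds}
Let $X=(\dd/\bar\dd)^{1/2}$. The inequality of arithmetic and geometric means gives
\begin{equation*}
\bar\beta\cA\sigma'\geq2X\geq2+2\log X.
\end{equation*}
By \eqref{eq:entropy} and the energy bound, the total loss in these two inequalities over $\cN_{\delta_2}$ is at most $CL\delta_2$. Since $\bar\beta\cA\bar\sigma=2$, the measure $\bar\beta\cA(\sigma'-\bar\sigma)$ has total variation at most $C\sqrt{L\delta_2}$ there.

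Take a smooth domain between $\cN_{2\delta_1}$ and $\cN_{\delta_1}$. On its boundary $|\sigma'-\bar\sigma|\leq CL\sqrt{\delta_1}$, by \eqref{eq:holder}. Solve $-\cA G=u$ in it with zero boundary values, where $u$ is smooth, $|u|\leq1$, and $u$ is supported in a fixed neighbourhood of $s$. Comparison with $C(1-\bar\sigma)$ gives $|G|\leq C$. Green's formula yields
\begin{equation*}
\Big|\int(\sigma'-\bar\sigma)u\Big|\leq C\delta_1^{-C}\sqrt{L\delta_2}+CL\sqrt{\delta_1}\leq N^{-c}.
\end{equation*}
So $\sigma-\bar\sigma$ has $L^1$ norm at most $N^{-c}$ near $s$. Since $\sigma$ is convex and $\bar\sigma$ is smooth, there is a $c_1\in(0,\frac1{10})$ for which it is likely that
\begin{equation}
\label{eq:macro}
|\nabla\sigma-\nabla\bar\sigma|\leq n^{-c_1}\quad\text{in a fixed neighbourhood of }s.
\end{equation}
Here and below $\nabla\sigma$ stands for any subgradient. We fix $\epsilon=c_1/10$ and $Q=D^2\bar\sigma(s)$.

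\subsection{The areas of the holes}
Let $U=P\cap\D(s,4n^{-\epsilon})$. Condition on $a$ outside $U$ and on its mean $\bar a$ over $U$. What remains is a simplex, with density proportional to $e^{-\cH}$. It is likely that some point of this simplex satisfies \eqref{eq:macro} and $\cH\leq2N$. We assume this. Then $\bar a=\det Q+O(n^{-\epsilon})$.

By \eqref{eq:alex}, $\sigma^a$ varies by at most $Cn^{-\epsilon}$ over the simplex. So at every point of the simplex $\nabla\sigma^a$ is within $Cn^{-\epsilon/2}$ of $\nabla(\bar\sigma-\rho_3)$ near $s$. In particular edges and holes there have diameter at most $Cn^{-\epsilon/2}$.

Let $n^{-\epsilon/4}\leq r\leq c$, and let $u>0$ be harmonic on $\D(s,Cr)$. On this disc $\sum\gamma_e|e|^2\leq Cr^2$, by the divergence theorem. For a cutoff function $\chi$, harmonicity gives
\begin{equation*}
\sum_{e=(p,q)}\gamma_e\,u(p)u(q)\,\big(d(\chi/u)\big)^2=\|d\chi\|^2\leq C.
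\end{equation*}
Hence $\sum\gamma_e(d\log u)^2\leq C$ where $\chi=1$, and there $\sum|e^*|\,|d\log u|\leq Cr$. Regard $u$ as a function on the holes. Averaging over radii, we find a circle around the holes of $\D(s,r)$ along which $\log u$ varies by at most $C$. The maximum principle gives Harnack's inequality $\max u\leq C\min u$ on $\D(s,r)$.

By Remark \ref{rem:beta}, this gives $\beta\leq C\cH/N$ near $s$. Applied at all the scales $r$, it gives $\osc_U\beta\leq n^{-c}\cH/N$. The simplex has $\ell^1$ diameter less than $N$, so $\cH\leq4N$ on all of it. Thus $\cH$ is $Cn^{-c}$-Lipschitz on the simplex in the $\ell^1$ norm.

Let $V\subset U$ have $k\leq|U|/2$ points, and condition also on the ratios of the $a_p$ within $V$ and within $U\setminus V$. The density of $X=\sum_Va_p$ has logarithmic derivative
\begin{equation*}
\frac{k-1}X-\frac{|U|-k-1}{|U|\bar a-X}+O(n^{-c}).
\end{equation*}
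So it is likely that
\begin{equation}
\label{eq:areas}
\frac1k\sum_{p\in V}a_p=\det Q+O(n^{-c}+Lk^{-1/2})
\end{equation}
for all such sets $V$ which are cut out by dyadic squares and have $k\geq L^C$.

\subsection{The local law}
Fix $\rho\in\D(s,2n^{-\epsilon})$. For $L^C\leq\ell\leq n^{1-\epsilon}$ consider $u_\ell(x)=(n/\ell)^2\sigma(\rho+\ell x/n)$ on $\D_1$, modulo affine functions. Let $u'_\ell$ have the same boundary values and constant density $\det Q$, and put $Q_\ell=D^2u'_\ell(0)$.

Suppose that $|u_\ell|\leq M:=|Q|+2$. Then \eqref{eq:areas} and Lemma \ref{lem:stable}, with cells of side about $\ell^{-1/2}$, give $|u_\ell-u'_\ell|\leq\ell^{-c}$. By Heinz's estimate,
\begin{equation}
\label{eq:taylor}
|u_\ell(x)-\tfrac12Q_\ell x\cdot x|\leq C|x|^3+\ell^{-c}\quad\text{on }\D_{1/2},
\end{equation}
modulo affine functions. If also $|Q_\ell-Q|\leq1$, it follows that $|u_{\theta\ell}|\leq M$ for a small constant $\theta$. Comparing \eqref{eq:taylor} at the two scales gives $|Q_{\theta\ell}-Q_\ell|\leq C\ell^{-c/3}$.

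At $\ell=n^{1-\epsilon}$, \eqref{eq:macro} gives $|u_\ell|\leq M$ and $|Q_\ell-Q|\leq n^{-c}$. The errors sum geometrically, so by induction $|Q_\ell-Q|\leq\ell^{-c}$ at all these scales. Now apply \eqref{eq:taylor} where its two error terms are equal, and use convexity to pass to gradients. Adding the resulting estimates along a segment gives the following theorem.

\begin{theorem}
\label{thm:local}
It is likely that for all $L^C\leq\ell\leq n^{1-\epsilon}$ and all $\rho,\rho'\in\D(s,2n^{-\epsilon})$ with $|\rho-\rho'|\leq\ell/n$,
\begin{equation*}
|\nabla\sigma(\rho)-\nabla\sigma(\rho')-Q(\rho-\rho')|\leq\ell^{1-c}/n.
\end{equation*}
In particular, on $\D(s,n^{-\epsilon})$ edges and holes have diameter at most $L^C/n$, and $\gamma_p\leq L^C$.
\end{theorem}

\section{Monotone pairs}
\label{sec:monotone}

This section is deterministic. We will apply it both to the spectral curve and to the honeycomb lattice.

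\subsection{Differences of ground states}
A \textit{pair} on a plane graph is an expression $F=\Phi+ih$, where $\Phi$ is a real function on vertices and $h$ is a real function on faces. For an oriented edge let $\delta\Phi$ be the value at its head minus that at its tail, and $\delta h$ the value on its left minus that on its right.

We extend $F$ to a continuous map. Divide the plane into a rectangle for each edge and a disc for each vertex and each face. On a rectangle interpolate $\Phi$ along the edge and $h$ across it. On the boundary of each disc one component is then constant, and we extend the other as a cone over its mean. The extension is linear in $F$. It sends the discs to null sets, and each rectangle to a rectangle of signed area $\delta\Phi\,\delta h$.

A pair is \textit{monotone} in a disc if $\delta\Phi\,\delta h\geq0$ on all edges, and no component of a set $\{\pm\Phi>c\}$ or $\{\pm h>c\}$ is compactly contained in the disc. For a monotone pair the degree over almost every point equals the number of its preimages.

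\begin{lemma}
\label{lem:monotone}
Let $m^1,m^2$ have maximal potentials $\Phi^1,\Phi^2$ for two systems of costs which agree and are generic in a disc. Then $\Phi^1-\Phi^2+i(h^1-h^2)$ is monotone in that disc.
\end{lemma}

\begin{proof}
Let $\Phi=\Phi^1-\Phi^2$. We have $\Phi(b)\geq\Phi(w)$ on edges tight for $\Phi^1$, and the reverse on edges tight for $\Phi^2$. With \eqref{eq:height} this gives $\delta\Phi\,\delta h\geq0$. Along a closed level line of $h^1-h^2$ the function $\Phi$ would be monotone, hence constant. The line would be a tight cycle, contrary to genericity.

Let $W$ be a component of $\{\Phi>c\}$ inside the disc. It contains the $m^1$ partners of its white vertices, and all $\Phi^2$-tight neighbours of its black vertices. So it has equally many vertices of each colour, and $m^2$ matches it to itself. Then $\Phi^2$ can be raised on $W$, contrary to maximality. The sets $\{\Phi<c\}$ are treated symmetrically.
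\end{proof}

\subsection{Improvement of flatness}

\begin{lemma}
\label{lem:flat}
There are constants $\theta,\eta_0>0$ with the following property. Suppose the faces of the graph have diameter at most $\eta_0$. Let $F$ and $F_\lambda$, for complex $|\lambda|\leq1/\eta_0$, be pairs such that the difference of any two is monotone in $\D_1$. If $|F|\leq1$ and $|F_\lambda-\lambda z|\leq\eta_0$ there, then $\osc_{\D_\theta}(F-\lambda z)\leq\theta^{3/2}/4$ for some $|\lambda|\leq C$.
\end{lemma}

\begin{proof}
By Taylor's formula it suffices to show that along any sequence with $\eta_0\to0$ a subsequence of the maps $F$ converges uniformly on $\D_{1/4}$ to a holomorphic function. Let $G=F-F_{10}$, and let $\mu$ give each edge the mass $\delta\Phi\,\delta h$ computed for $G$. Since $|G+10z|\leq1+o(1)$, the map $G$ on $\D_{9/10}$ has degree $1$ over $\D_7\supset G(\D_{1/2})$. Hence $\mu(\D_{1/2})\leq C$.

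We claim that for fixed $z_0,r$ with $\D(z_0,13r)\subset\D_{1/2}$,
\begin{equation}
\label{eq:oscarea}
\osc_{\D(z_0,r)}G\leq C\mu(\D(z_0,13r))^{1/2}+o(1).
\end{equation}
Passing to the dual graph exchanges the real and imaginary parts, so we consider $u=\Im G$, and we translate $z_0$ to $0$. Suppose $u(x)-u(y)=k$, with $x,y\in\D_r$ and $k$ bounded away from zero. For $1\leq j\leq78$ put
\begin{equation*}
\lambda_j=\frac k{10^4r}e^{2\pi ij/3},\qquad G_j=F_{10+\lambda_j}-F_{10}-\text{const}=\lambda_jz+o(1).
\end{equation*}
On $\D_{12r}$ we have $|G_j|\leq k/800$. Choose generic levels $c_j\in u(y)+\frac k{80}[j,j+\frac12]$. The subsets $\{u-\Im G_j>c_j\}$ of $\D_{12r}$ decrease with $j$, contain $x$, and omit $y$. Since $G-G_j$ is monotone, they have no closed boundary curves. So the component of $x$ is separated from $y$ by a cross-cut $\Gamma_j$ of $\D_{12r}$ on its boundary. The cross-cuts are nested and all meet $\D_r$. Orient them with $x$ on the left. Their terminal points $z_j$ then lie in order on the circle.

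On an edge along $\Gamma_j$ let $(a,b)$ and $(a',b')$ be the values of $(\delta h,\delta\Phi)$ for $G$ and $G_j$. Then $a>a'$, so $b\geq b'$. If $b'>0$, then $a'\geq0$ and $(a-a')b'\leq ab$. Averaging over $c_j$, we can therefore choose it so that $\Re G_j$ increases by at most $160\mu(\D_{13r})/k$ along every arc of $\Gamma_j$.

If $\mu(\D_{13r})\leq10^{-7}k^2$, this gives $\Re(\lambda_jz_j)\leq3|\lambda_j|r=|\lambda_jz_j|/4$. But for any $z$, one of three consecutive indices has $\Re(\lambda_jz)\geq|\lambda_jz|/2$. So three consecutive points $z_j$ span an angle of at least $1/4$. There are $26$ disjoint triples and $26/4>2\pi$, which is impossible. This proves \eqref{eq:oscarea}.

By the maximum principle and \eqref{eq:oscarea}, the squared oscillation of $G$ on $\D(z,r)$ is at most $C\mu(\D(z,2r')\setminus\D(z,r'/2))+o(1)$, for $z\in\D_{1/4}$ and any $r\leq r'\leq1/8$. Averaging over dyadic $r'$ bounds it by $C/\log(1/r)+o(1)$. So along a subsequence $F$ converges uniformly to a continuous function, and $\mu$ converges to a finite measure.

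The limit of \eqref{eq:oscarea} bounds the difference quotients of $F$ in $L^2$, so $F\in W^{1,2}$. By Stepanov's theorem it also shows that $F$ is differentiable almost everywhere. Each $F-\lambda z$ is a uniform limit of maps of non-negative degree. At a point of differentiability we therefore have $|\partial F-\lambda|\geq|\bar\partial F|$ for every $\lambda$. Hence $\bar\partial F=0$, and $F$ is holomorphic.
\end{proof}

A \textit{test function of scale} $R\geq1$ is a function $\phi$ supported in a disc of radius $R$, with $|\phi|\leq R^{-1}$ and $|\nabla\phi|\leq R^{-2}$. For a pair on the honeycomb lattice and a domain $\Omega$, let $[F]_\Omega$ be the supremum of the numbers $|\int F\,\bar\partial\phi|$ over test functions supported in $\Omega$, and of the oscillations of $F$ on unit discs in $\Omega$.

\begin{corollary}
\label{cor:holo}
Let $r$ be large and $1/r\leq\eta\leq1$. Let $F$ and $F_\lambda$, for $|\lambda|\leq CA/r$, be pairs on the honeycomb lattice whose differences are monotone in $\D_{2r}$. If $|F|\leq A$ and $|F_\lambda-\lambda z|\leq\eta A$ there, then $[F]_{\D_r}\leq C\eta^{1/3}A$.
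\end{corollary}

\begin{proof}
Work around a point of $\D_r$, and put $A_k=4\theta^{3k/2}A$. Suppose that $F-\lambda_kz$ oscillates by at most $A_k/2$ on the disc of radius $\theta^kr$. Apply Lemma \ref{lem:flat} to $(F-F_{\lambda_k})/A_k$ and the pairs $(F_\lambda-F_{\lambda_k})/A_k$, after subtracting constants. As long as $A_k\geq C\eta A$, we get the same statement for $k+1$, with $|\lambda_{k+1}-\lambda_k|\leq C\theta^{k/2}A/r$.

So on every disc of radius $\eta^{2/3}r$ the map $F$ is within $C\eta A$ of a holomorphic affine function with derivative $O(A/r)$. This bounds its oscillation on unit discs. Splitting $\phi$ by a partition of unity at that scale gives $|\int F\,\bar\partial\phi|\leq C\eta A\cdot\eta^{-2/3}$.
\end{proof}

\section{Dependence on the slope}
\label{sec:slope}

Condition on a function $\sigma$ satisfying the likely estimates of Section \ref{sec:shape}. Fix a face $f$ and a vertex $x$ on its boundary, and put
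\begin{equation*}
\psi(p)=h^p(f)-p\wedge f-t(p),\qquad\varphi(v)=\Phi_v(x)-B_v\cdot f.
\end{equation*}
These are periodic in $(f,x)$, so there are only $O(N)$ cases. The function $\psi$ vanishes at the corners, and by Theorem \ref{thm:law} its other values modulo $1$ are independent and uniform. By \eqref{eq:gamma}, the inequalities \eqref{eq:cert} and \eqref{eq:cert2} hold with $\psi,\varphi$ in place of $H^f-t,\Phi^x$. We show that $\psi$ and $\varphi$ vary slowly near $s$.

For a set $U$ of interior points, let $G_U$ be the Green's function, and let $\psi^U$ be harmonic on $U$ and equal to $\psi$ elsewhere. We have $\psi(p)-\psi^U(p)=\langle d\psi,dG_U(p,\cdot)\rangle$, and a unit current is at most $1$ on each edge. So \eqref{eq:cert} gives
\begin{equation}
\label{eq:trivial}
|\psi-\psi^U|\leq\tfrac12\#\{\text{edges meeting }U\}.
\end{equation}
In particular $|\psi|\leq N$.

\subsection{Concentration}
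In the \textit{local case} $U$ consists of the points in a disc of radius $\ell/n$ inside $\D(s,n^{-\epsilon})$, with $\ell\geq L^C$, and we put $\Xi=L^C\ell^{3/2}$. In the \textit{global case} $U$ consists of all interior points, so that $\psi^U=0$, and we put $\Xi=L^Cn^{9/5}$.

For $\chi$ supported in $U$, let $\cM(\chi)$ be the minimum of $\frac12\|d\chi'\|^2$ over $\chi'$ supported in $U$ and equal to $\chi$ modulo $1$. By \eqref{eq:cert2}, $\chi_0=\psi-\psi^U$ attains $\cM(\chi_0)$. A minimizer has $|\cL\chi'(p)|\leq\gamma_p/2$ on $U$, so changing $\chi$ at $p$ changes $\cM$ by at most $\gamma_p$.

For a fixed $\chi$, the mean $\cM_0$ of $\cM(\psi1_U+\chi)$ does not depend on $\chi$. By McDiarmid's inequality a deviation $u$ from it has probability at most $2\exp(-2u^2/\sum_U\gamma_p^2)$. In the global case we apply \eqref{eq:sumgamma}. In the local case $\sum_U\gamma_p^2\leq L^C\ell^2$, and $\psi^U$ is determined on $U$ by at most $L^C\ell$ boundary values in $[-N,N]$. We take a union bound over an $N^{-C}$-net of these values, using that $\cM$ is $N^C$-Lipschitz. In both cases, for any $N^C$ prescribed functions $\chi$, it is likely that
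\begin{equation}
\label{eq:conc}
|\cM(\chi_0+\chi)-\cM_0|\leq\Xi.
\end{equation}

Since $\cM(\chi_0+\chi)\leq\frac12\|d\chi_0+d\chi\|^2$, applying this to $0$ and to two opposite multiples of $\chi$ gives
\begin{equation}
\label{eq:psi}
|\langle d\chi_0,d\chi\rangle|\leq2\sqrt\Xi\,\|d\chi\|.
\end{equation}

Next let $\pi$ be the unit flow along a path from $v'$ to $v$, and let $\chi$, supported in $U$, minimize $\mathcal R=\|\pi-d\chi\|^2$. For an integer $k$ let $\chi_1$ attain $\cM(\chi_0+k\chi)$. Apply \eqref{eq:cert2} to the integer flow $K=k\pi+d(\chi_1-\chi_0-k\chi)$. Since $d\chi_1$ is orthogonal to $d\psi^U$ and to $\pi-d\chi$, we get
\begin{equation*}
k\big(\varphi(v)-\varphi(v')-\langle d\psi^U,\pi\rangle\big)\leq\cM(\chi_0+k\chi)-\cM(\chi_0)+\tfrac12k^2\mathcal R.
\end{equation*}
With $k=\pm\lceil\sqrt{\Xi/\mathcal R}\rceil$ and \eqref{eq:conc}, this gives
\begin{equation}
\label{eq:phi}
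|\varphi(v)-\varphi(v')-\langle d\psi^U,\pi\rangle|\leq C\big(\mathcal R+\sqrt{\mathcal R\Xi}\big).
\end{equation}

\subsection{Comparison with harmonic functions}

\subsubsection{The heights}
Let $V=P\cap\D(p,r)\subset U$, where $r\geq L^C/n$ and the disc lies in $\D(s,n^{-\epsilon})$. Let $R$ be the radius of $U$ in the local case and $R=L$ in the global case. For $\chi=G_U(p,\cdot)-G_V(p,\cdot)$,
\begin{equation*}
\langle d\chi_0,d\chi\rangle=\psi^V(p)-\psi^U(p),\qquad\|d\chi\|^2=\chi(p)\leq M:=\max_{q\notin V}G_U(p,q).
\end{equation*}

The function $u=\min(G_U(p,\cdot),M)$ has $\|du\|^2\leq M$, and equals $M$ on a path from $p$ to the complement of $V$. By Theorem \ref{thm:local} the holes along this path form a connected set of diameter at least $cr$. Fix two directions in the open negative quadrant. For one of them, the rays leaving this set form a family of width at least $cr$. Each ray reaches the hole of a point outside $U$ within distance $CR$. In the global case this is because $\max\omega\leq L$, so that the hole of $\e_3$ contains $(-\infty,-L]^2$. Integrating over the rays, and cutting the segments $e^*$ to a disc of radius $CR$,
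\begin{equation*}
crM\leq\sum_e|du(e)|\,|e^*|\leq\sqrt M\Big(\sum_e|e|\,|e^*|\Big)^{1/2}\leq C\sqrt M\,R.
\end{equation*}
The last step is the divergence theorem for the Legendre transform of $\sigma$. By \eqref{eq:psi},
\begin{equation*}
|\psi^V(p)-\psi^U(p)|\leq C\sqrt\Xi\,R/r.
\end{equation*}

Start from radius $L^C/n$, where \eqref{eq:trivial} applies, and double the radius repeatedly. In the local case we obtain $|\psi-\psi^U|\leq L^C\ell^{3/4}$ on the inner half of $U$. One more step, from radius $n^{-\epsilon}/2$ to the global case, gives
\begin{equation}
\label{eq:psiglobal}
|\psi|\leq L^Cn^{9/10+\epsilon}\quad\text{on }\D(s,n^{-\epsilon}/2).
\end{equation}

\subsubsection{The potentials}
In the local case let $v,v'$ lie in the inner half of $U$, and join them by two segments through a uniform point of that half. This path crosses an edge at distance $u/n$ from $\{v,v'\}$ with probability at most $L^C/(1+u)$. Its mean is a flow of energy at most $L^C$, so $\mathcal R\leq L^C$. Let $\varphi^U$ be the conjugate of $\psi^U$, defined by $d^*\varphi^U=\gamma\,d\psi^U$. By \eqref{eq:phi} and the bound on the heights, on the inner half of $U$,
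\begin{equation}
\label{eq:replace}
\osc(\psi-\psi^U)+\osc(\varphi-\varphi^U)\leq L^C\ell^{3/4}.
\end{equation}

In the global case join $v$ to a uniform point of $\D(s,n^{-\epsilon}/2)$, and continue in the direction $s-\e_3$ to the side $\rho_3=0$. The path ends in $v_3$. On the strip swept out by the second segment $\nabla\sigma$ is bounded, by \eqref{eq:Bbound} and $|\sigma^a|\leq2\rho_3$. So $\Delta\sigma$ has bounded mass there. The second segment crosses an edge with probability at most $Cn^\epsilon$ times the length of that edge inside the strip. Hence $\mathcal R\leq L^Cn^{2\epsilon}$, and
\begin{equation}
\label{eq:phiglobal}
|\varphi-\varphi(v_3)|\leq L^Cn^{9/10+\epsilon}\quad\text{on }\D(s,n^{-\epsilon}/2).
\end{equation}
By \eqref{eq:v3}, $\varphi(v_3)$ does not depend on $(f,x)$, up to an error $O(\min\omega)=O(1)$.

\subsection{Linear response}
Let $\kappa=\sqrt{\det Q}$, and choose a linear complex coordinate $z$ on $\mathbf 1^\perp$ such that
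\begin{equation*}
Q(y,y')+i\kappa\,y\wedge y'=\overline{z(y)}\,z(y').
\end{equation*}
Use $\overline{z(\rho-s)}$ as a coordinate on $\cN$. In this orientation a harmonic function $u$ and its conjugate $u^*$ form a monotone pair $u^*+i\kappa u$ on the dual of the triangulation. By \eqref{eq:gamma} the pairs $B_v\cdot y+i\kappa\,p\wedge y$ are of this kind. By Theorem \ref{thm:local} they are close to the holomorphic affine functions at every scale between $L^C/n$ and $n^{-\epsilon}$.

Apply Lemma \ref{lem:flat} repeatedly, subtracting one of these pairs at each step. The oscillation of the remainder decreases by the factor $\theta^{3/2}$ at each step, so the vectors $y$ form a convergent series. For every harmonic pair $F$ and $L^C/n\leq r\leq R\leq n^{-\epsilon}$ we get
\begin{equation}
\label{eq:lip}
\osc_{\D(s,r)}F\leq C(r/R)\osc_{\D(s,R)}F.
\end{equation}

Consider the pairs $\varphi^U+i\kappa\psi^U$ for discs $U$ about $s$ with dyadic radii $\ell'/n$. By \eqref{eq:replace}, consecutive ones differ by a harmonic pair of oscillation at most $L^C\ell'^{3/4}$. The largest one is bounded by \eqref{eq:psiglobal} and \eqref{eq:phiglobal}. Summing \eqref{eq:lip} over $\ell'\geq\ell$ gives
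\begin{equation*}
\osc_{\D(s,\ell/n)}(\varphi+i\kappa\psi)\leq L^C\ell^{3/4}+L^C\ell\,n^{-1/10+2\epsilon}\leq\ell^{1-c}.
\end{equation*}

For a vertex $p$ of a triangle $v$, let $F_{p,v}=\Phi_v+i\kappa h^p$, a pair on the honeycomb lattice. Let $\bar F(y)=\nabla\bar\sigma(s)\cdot(y_1,y_2)+i\kappa\,s\wedge y$. We now let $(f,x)$ vary, and evaluate $B_v$ by Theorem \ref{thm:local} and \eqref{eq:macro}. The last estimate, together with \eqref{eq:psiglobal} and \eqref{eq:phiglobal}, becomes the following theorem.

\begin{theorem}
\label{thm:response}
Let $p$ be a point of $P$ closest to $s$. It is likely that on any disc of radius $O(n)$, up to additive constants,
\begin{align}
\label{eq:apriori}
F_{p,v}&=\bar F+O(n^{1-3\epsilon}),\\
\label{eq:response}
F_{p',v'}-F_{p,v}&=\overline{z(p'-p)}\,z+O(\ell^{1-c})
\end{align}
for all $L^C\leq\ell\leq n^{1-2\epsilon}$, all $p'$ with $|p'-p|\leq\ell/n$, and all triangles $v\ni p$, $v'\ni p'$.
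\end{theorem}

\section{Height fluctuations}
\label{sec:height}

We now prove Theorem \ref{thm:main}. Here $n$ is the radius in that theorem, distances are measured in the coordinate $z$, and $L=\log^4n$. Let $A$ be a sufficiently high power of $L$. Put $r_k=2^k$, and choose $k_0$ and $k_1$ with $r_{k_0}^{1-5\epsilon/2}\asymp A$ and $r_{k_1}\asymp n$, so that $\D_{r_{k_1}}$ contains all the regions of the theorem.

For $k_0\leq k\leq k_1$ choose a lattice satisfying \eqref{eq:lattice}, of prime index $N_k\asymp r_k^2$, such that discs of radius $100r_k$ embed in the torus. Let $F_k$ be the pair $F_{p,v}$ of Theorem \ref{thm:response} for this lattice, with $v$ chosen as a function of $\sigma$ and with $F_k(0)=0$. The law of its increments is translation invariant. So $\E F_k$ has periodic gradient, and $\Im\E F_k(f)=\kappa\,p\wedge f$.

The statements below at level $k$ fail with probability at most $n^{Ck}e^{-L}$, which is smaller than any power of $n$. By \eqref{eq:slack} and \eqref{eq:Bbound}, $|\nabla F_k|\leq N_k^C(1+\max\omega)$. The exceptional events therefore contribute negligibly to all expectations.

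\subsection{Two estimates}
Let $F$ be the pair of any matching with a maximal potential, for costs that agree with those of $F_k$ on $\D(y,100r_k)$. Apply Lemma \ref{lem:monotone} and Corollary \ref{cor:holo} to $F-F_k$, taking the pairs in \eqref{eq:response} as the $F_\lambda$, with $\ell=CA'$. For $A\leq A'\leq cr_k^{1-2\epsilon}$ we obtain
\begin{equation}
\label{eq:locality}
\osc_{\D(y,100r_k)}(F-F_k)\leq A'\quad\Longrightarrow\quad[F-F_k]_{\D(y,50r_k)}\leq A'^{\,1-c}.
\end{equation}

Next let $F$ be a pair whose gradient is periodic under the $k$-th lattice, and whose imaginary part has mean gradient $O(1/r_k)$. Let $[F]$ be the supremum of $[F]_\Omega$ over discs $\Omega$ of radius $r_k$. Then on any disc of radius $O(r_k)$
\begin{equation}
\label{eq:liouville}
\osc F\leq C\log n\,([F]+1).
\end{equation}
Indeed, the mean of $\bar\partial F$ is $O([F]/r_k)$. Together with the assumption on the imaginary part, this bounds the linear part of $F$. The periodic part, smoothed at scale $1$, is up to a constant the convolution of $\bar\partial F$ with the smoothed periodic Cauchy kernel. That kernel is a sum of $O(\log n)$ bounded multiples of test functions. Only $n^C$ fixed test functions enter this argument.

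\subsection{Induction on scales}
We prove that on discs of radius $100r_k$
\begin{align}
\label{eq:indA}
\osc(F_k-\E F_k)&\leq A&&\text{for }k\geq k_0,\\
\label{eq:indB}
\osc(\E F_k-\E F_{k-1})&\leq AL&&\text{for }k>k_0.
\end{align}
By \eqref{eq:apriori} and the choice of $k_0$, we have $\osc(F_{k_0}-\bar F)\leq A^{1-c}$. This gives \eqref{eq:indA} at level $k_0$. Assume both statements at all levels below $k$.

\subsubsection{The mean}
Let $F=F_k-\E F_{k-1}$, and let $A'$ be its largest oscillation on a disc of radius $100r_k$. By \eqref{eq:apriori}, $A'\leq Cr_k^{1-3\epsilon}$. Cover the torus by boundedly many discs of radius $r_{k-1}$. For each centre $y$, build a copy of $F_{k-1}$ from the costs in $\D(y,100r_{k-1})$, completed by fresh independent costs. Write
\begin{equation*}
F=(F_k-F_{k-1})+(F_{k-1}-\E F_{k-1}).
\end{equation*}
By \eqref{eq:indA} and \eqref{eq:locality} at level $k-1$, we have $[F]\leq(A+A')^{1-c}+CA$. By \eqref{eq:liouville},
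\begin{equation*}
A'\leq C\log n\,\big(A+A'^{\,1-c}\big).
\end{equation*}
Since $A$ is a high power of $\log n$, it follows that $A'\leq CA\log n$. Taking expectations gives \eqref{eq:indB}.

\subsubsection{The fluctuations}
Fix a test function $\phi$ of scale $R\leq r_k$. For $k_0\leq j\leq k$ let $\chi_{j,y}$ be a partition of unity at scale $r_j$, indexed by a grid of mesh $r_j$. For $j<k$ let $F_{j,y}$ be a copy of $F_j$ built from the costs of $F_k$ in $\D(y,100r_j)$, completed by fresh independent costs. Let $F_{k,y}=F_k$, and put
\begin{equation*}
X_j=\sum_y\int F_{j,y}\,\bar\partial(\phi\chi_{j,y}).
\end{equation*}
Then $X_k=\int F_k\,\bar\partial\phi$, and
\begin{equation*}
X_{j+1}-X_j=\sum_{y,y'}\int(F_{j+1,y'}-F_{j,y})\,\bar\partial(\phi\chi_{j,y}\chi_{j+1,y'}).
\end{equation*}

Each difference $F_{j+1,y'}-F_{j,y}$ that occurs here oscillates by at most $3AL$ on $\D(y,100r_j)$. This follows from the induction hypothesis when $j+1<k$, and from the bound on $A'$ when $j+1=k$. The choice of $k_0$ ensures that \eqref{eq:locality} applies.

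Let $q=\max(1,R/r_j)$. The sum has $O(q^2)$ terms, and by \eqref{eq:locality} each is at most $A^{1-c}/q$. The terms split into boundedly many independent families. After truncation, Hoeffding's inequality shows that $X_{j+1}-X_j$ is within $LA^{1-c}$ of its mean. The same argument applies to $X_{k_0}$, after subtracting $\bar F$. Summing over $j$,
\begin{equation*}
\Big|\int(F_k-\E F_k)\,\bar\partial\phi\Big|\leq CLA^{1-c}\log n.
\end{equation*}

Summing \eqref{eq:locality} over $j$ also bounds the oscillation of $F_k-\E F_k$ on unit discs by $CA^{1-c}\log n$. We take a union bound over the test functions used in \eqref{eq:liouville}, and obtain
\begin{equation*}
\osc(F_k-\E F_k)\leq CLA^{1-c}\log^2n\leq A.
\end{equation*}
This proves \eqref{eq:indA} and completes the induction.

\subsection{Planar boundary conditions}
Build $F_{k_1}$ from the given costs in $\D_{r_{k_1}}$. By \eqref{eq:indA} and $|p-s|\leq C/n$, the function $h^p(f)-s\wedge f$ oscillates by at most $CA$ in that disc.

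Let $h$ be the height function of the ground state of a region $\Omega$ in the disc. A closed level line of $h-h^p$ in $\Omega$ would be a cycle alternating between the two matchings. Neither matching can be improved by exchanging its edges along the cycle: one is a ground state, and the other has a potential. So the two would have equal costs on the cycle, which almost surely does not happen. Hence $h-h^p$ attains its maximum and its minimum on $\partial\Omega$. Since $A$ is a power of $\log n$, Theorem \ref{thm:main} follows. \qed

\begin{remark}
This section uses the distribution of the costs only through Theorem \ref{thm:response}, the absence of atoms, and a moment bound. Extending Theorem \ref{thm:main} to another continuous distribution with all moments is thus reduced to proving the analogue of Theorem \ref{thm:response} for it.
\end{remark}

\end{document}
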